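# On the Beth property for quantifiers of bounded arity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Add to first order logic finitely many generalized quantifiers, or any family of them of bounded arity. If the resulting regular logic has the Beth property, in particular if it has interpolation, then it is first order logic. No compactness or Löwenheim–Skolem property is assumed, and the proof is in ZFC.

## §0 Introduction

Our subject is definability in logics with generalized quantifiers. The starting point is Shelah [Sh:750], where strongly homogeneous models are built for the cofinality logics of [Sh:43]. Such models are a tool for studying the Beth property. They come from [Sh:199], which shows that the Beth closure of $\mathbb L(Q^{\rm cf}_{\le 2^{\aleph_0}})$ is compact. That closure is formed by adding a new quantifier for each implicit definition, and iterating. One would rather have a logic given by a few quantifiers.

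**0.1 Question.** Can finitely many generalized quantifiers, not all first order definable, generate a regular logic with interpolation, or at least with the Beth property?

For interpolation this is listed as open in Väänänen's survey [Va25]. See also [HeLu91], and [Sh:702, 3.21] for a relative which allows second order quantifiers.

By Lindström [Li69] the answer is no if every satisfiable sentence has a countable model. The Beth property fails for cardinality quantifiers by Friedman [Fr73], and for the cofinality quantifier by Makowsky–Shelah [MaSh79]. Two later results are closest to ours. Caicedo [Ca90] gave a negative answer for a wide class of quantifiers, including the monadic ones and those on linear orders. Hella–Luosto [HeLu92], building on Hella [He89], proved that for regular uncountable $\aleph_\alpha$ the Beth closure of $\mathbb L(Q^{\rm card}_{\ge\aleph_\alpha})$ is not contained in $\mathbb L_{\infty,\omega}$ with all $n$-ary quantifiers. The first result restricts the generating quantifiers, and the second needs a specific quantifier to be present.

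We prove that the answer to 0.1 is no in all cases. In fact, *first order logic is the only regular logic generated by quantifiers of bounded arity which has the Beth property* (2.8). If infinite conjunctions are also allowed, the Beth property forces the logic to lie inside $\mathbb L_{\infty,\omega}$ and every satisfiable sentence to have a countable model (2.9). In particular, the compact logic of [Sh:199] is not finitely generated (2.10).

In §1 we turn systems of parity equations into implicit definitions. This combines three known devices:

- the parity twisting of Cai–Fürer–Immerman [CFI92], used against $n$-ary quantifiers in [He96];
- Hella's bijective back-and-forth argument [He89];
- the trees of structures used to refute the Beth property in [Fr73], [Gr74] and [MaSh79].

The main new step is in §2, where suitable equations are extracted from an *arbitrary* class which is not first order. In the central case the equations are locally solvable, yet a global solution, even in a nonstandard model, would give an isomorphism between a member and a non-member of the class. The idea of writing back-and-forth systems into a sentence is from [Li69].

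By Mekler–Shelah [MkSh:166] it is consistent that $\mathbb L(Q^{\rm card}_{\ge\aleph_1})$ has the weak Beth property. So our theorem cannot be proved with "weak Beth" in place of "Beth". We do not settle the following.

**0.2 Question.** Does some finitely generated proper extension of first order logic have $\Delta$-interpolation?

**0.3 Notation.** 1) $\mathbb L$ is first order logic. A *logic* $\mathcal L$ is a regular logic in the sense of [Eb85]. So it includes $\mathbb L$, respects isomorphism, and is closed under renaming, the first order operations, substitution and relativization.

2) Structures are one-sorted and non-empty. Vocabularies are finite sets of predicates of positive arity, and $\mathcal L\le\mathcal L'$ refers to such vocabularies. Formulas have finitely many free variables. "Countable" includes finite.

3) For sets, $+$ is symmetric difference. For integers, $\equiv$ is congruence modulo 2. When a structure is assembled from several sets, we take them to be disjoint.

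**0.4 Definition.** 1) A *quantifier* (see [Li66]) is a class $K$ of $\sigma$-structures closed under isomorphism, where $\sigma=\{R_1,\dots,R_k\}$. Its *arity* ${\rm ar}(K)$ is the least $n\ge1$ bounding the arities of the $R_j$. The formula
$$Q_K\,x_0,\bar x_1,\dots,\bar x_k\,(\varphi_0(x_0),\varphi_1(\bar x_1),\dots,\varphi_k(\bar x_k))$$
says that the set defined by $\varphi_0$, with the relations defined on it by $\varphi_1,\dots,\varphi_k$, is a structure in $K$. Parameters are allowed.

2) For a family $\mathbf Q$ of quantifiers, $\mathbb L(\mathbf Q)$ and $\mathbb L_{\infty,\omega}(\mathbf Q)$ are obtained by adding these formation rules to $\mathbb L$ and $\mathbb L_{\infty,\omega}$. Let $\mathbf Q_n$ be the family of all quantifiers of arity $\le n$.

3) The *rank* of a formula is its quantifier rank, each application of $\exists$ or $Q_K$ counting once. It is an ordinal, and it is finite for formulas of $\mathbb L(\mathbf Q_n)$.

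**0.5 Definition.** 1) A sentence $\Theta$ in the vocabulary $\tau\cup\{P\}$ *implicitly defines* $P$ when every $\tau$-structure has at most one expansion to a model of $\Theta$. An *explicit definition* for $\Theta$ is a $\tau$-formula $\chi$ such that $\Theta\models\forall\bar x\,(P(\bar x)\leftrightarrow\chi(\bar x))$.

2) ${\rm Beth}(\mathcal L,\mathcal L')$ means that every implicit definition in $\mathcal L$ has an explicit definition in $\mathcal L'$. The *Beth property* is ${\rm Beth}(\mathcal L,\mathcal L)$. It follows from interpolation; see [Eb85] or [Va25].

**0.6 Definition.** Let $A,B$ be disjoint $\sigma$-structures.

1) A relation $f\subseteq A\times B$ *covers* $x\in A\cup B$ when $x$ is in its domain or its range.

2) For sets $I,I'$ of partial isomorphisms from $A$ to $B$, write $I\to I'$ when for all $f\in I$ and $x\in A\cup B$, some member of $I'$ extends $f$ and covers $x$.

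3) $A\equiv_\alpha B$ when there are non-empty $I_\beta$ for $\beta\le\alpha$ such that $I_\gamma\to I_\beta$ whenever $\beta<\gamma\le\alpha$.

4) $A\equiv_\infty B$ when there is a non-empty $I$ with $I\to I$.

The following is classical (Fraïssé, Karp, Scott; see [Ba75, Ch. VII] and [Eb85]).

**0.7 Fact.** A quantifier $K$ is first order definable iff it is closed under $\equiv_k$ for some $k<\omega$. It is definable in $\mathbb L_{\infty,\omega}$ iff it is closed under $\equiv_\alpha$ for some ordinal $\alpha$.

## §1 On parity systems and implicit definitions

We show that if a sentence forbids solutions of locally solvable parity equations, then it yields an implicit definition which $n$-ary quantifiers cannot make explicit.

**1.1 Definition.** 1) A *parity system* $\mathbf s$ consists of a non-empty set $V$, a set $E$, subsets $E_v\subseteq E$ for $v\in V$, and a function $c:V\to\{0,1\}$.

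2) A *position* is a pair $(Y,W)$ of finite sets $Y\subseteq E$ and $W\subseteq V$ such that $|Y\cap E_v|\equiv c(v)$ for all $v\in W$.

3) A position $(Y',W')$ *extends* $(Y,W)$ when $W\subseteq W'$ and $Y'\cap E_v=Y\cap E_v$ for all $v\in W$.

4) By recursion on $\alpha$, let ${\rm Pos}_\alpha$ be the set of positions which, for every $\beta<\alpha$ and finite $W_1\subseteq V$, have an extension $(Y',W')\in{\rm Pos}_\beta$ with $W_1\subseteq W'$. Note that ${\rm Pos}_\alpha\subseteq{\rm Pos}_\beta$ for $\beta\le\alpha$.

5) $\mathbf s$ is *$\alpha$-consistent* when $(\emptyset,\emptyset)\in{\rm Pos}_\alpha$.

**1.2 Definition.** Let $\tau_0$ consist of unary predicates $V,S$, binary predicates $H,\sim$, and a ternary predicate $\oplus$. Let $F$ be a structure whose vocabulary includes $\tau_0$.

1) For $v\in V^F$ let $H_v=\{y:H(v,y)\}$ and $S_v=H_v\cap S^F$.

2) A *solution* of $F$ is a family $\langle y_v:v\in V^F\rangle$ such that $y_v\in S_v$ and $y_v\sim y_w$ for all $v,w\in V^F$. It need not be definable in $F$.

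3) $F$ *presents* the parity system $\mathbf s$ when:

- (a) $V^F=V$, and $H_v=\{(v,h):h\subseteq E_v\text{ finite}\}$ for $v\in V$;
- (b) $(v,h)\in S^F$ iff $|h|\equiv c(v)$;
- (c) $(v,h)\sim(w,h')$ iff $h\cap E_w=h'\cap E_v$;
- (d) $\oplus$ is the graph of $(v,h)\oplus(v,h')=(v,h+h')$;
- (e) the predicates of $\tau_0$ hold in no other cases.

$F$ may have further elements and further relations.

**1.3 Theorem.** *Let $n\ge2$. Let $\psi$ be a sentence of a logic $\mathcal L$, in a vocabulary $\tau_1\supseteq\tau_0$, such that no model of $\psi$ has a solution. Then there are $\tau\supseteq\tau_1$, a unary predicate $P\notin\tau$, and a sentence $\Theta\in\mathcal L(\tau\cup\{P\})$ such that:*

- *(a) the predicates of $\tau\setminus\tau_1$ have arity $\le n+1$;*
- *(b) $\Theta$ implicitly defines $P$;*
- *(c) for every ordinal $\alpha$, if some model of $\psi$ presents an $\alpha$-consistent parity system, then $\Theta$ has no explicit definition of rank $\le\alpha$ in $\mathbb L_{\infty,\omega}(\mathbf Q_n)$.*

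*Remark.* Each unknown will be split into $n+1$ summands, and only the parity of the sum will be visible. An $n$-tuple misses one of the summands, and we use that one to correct the parity.

**1.4 Definition.** Let $\tau$ consist of $\tau_1$ and the following new predicates: a unary $F$, a binary $\approx$, ternary $D,{\rm Ch}_0,\dots,{\rm Ch}_n$, and $(n+1)$-ary $Z_0,Z_1$. Elements outside $F$ are called *nodes*. Write ${\rm Ch}_i(u,v)=\{a:{\rm Ch}_i(u,v,a)\}$.

$\Theta$ is the conjunction of the following, where $u$ ranges over nodes, $v,w$ range over $V$, and $i\le n$.

- (a) $F$ is non-empty, the predicates of $\tau_1$ hold only of members of $F$, and the $\tau_1$-structure on $F$ satisfies $\psi$.
- (b) For $y,z\in H_v$ there is exactly one element $y\oplus z$, and it lies in $H_v$. If also $y',z'\in H_w$, $y\sim y'$ and $z\sim z'$, then $y\oplus z\sim y'\oplus z'$.
- (c) ${\rm Ch}_i(u,v)$ consists of nodes. For $a,b\in{\rm Ch}_i(u,v)$ there is exactly one $y$ with $D(a,b,y)$. It is denoted $d(a,b)$, and it lies in $H_v$.
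- (d) If $a,b\in{\rm Ch}_i(u,v)$, $a',b'\in{\rm Ch}_i(u,w)$, $a\approx a'$ and $b\approx b'$, then $d(a,b)\sim d(a',b')$.
- (e) If $a_i,b_i\in{\rm Ch}_i(u,v)$ for all $i\le n$, and $Z_0(\bar a)$ and $Z_1(\bar b)$ hold, then $d(a_0,b_0)\oplus\dots\oplus d(a_n,b_n)\in S$. Sums are bracketed to the left.
- (f) $P$ consists of nodes. For each node $u$, each set ${\rm Ch}_i(u,v)$ has exactly one member $a^v_i$ in $P$, and $a^v_i\approx a^w_i$ for all $v,w,i$. Moreover $Z_\ell(a^v_0,\dots,a^v_n)$ holds for all $v$, where $\ell=1$ if $u\in P$ and $\ell=0$ otherwise.

All of this is first order, except for the relativization of $\psi$ in (a).

**1.5 Claim.** *$\Theta$ implicitly defines $P$.*

*Proof.* Suppose $(M,P)$ and $(M,P')$ satisfy $\Theta$ and $u\in P'\setminus P$. Then $u$ is a node. Let $a^v_i$ and $b^v_i$ be the members of ${\rm Ch}_i(u,v)$ in $P$ and in $P'$ respectively. Put
$$y_v=d(a^v_0,b^v_0)\oplus\dots\oplus d(a^v_n,b^v_n)\in H_v.$$
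By (f) we have $Z_0(\bar a^v)$ and $Z_1(\bar b^v)$, so $y_v\in S_v$ by (e). By (f) and (d), $d(a^v_i,b^v_i)\sim d(a^w_i,b^w_i)$ for each $i$, so $y_v\sim y_w$ by (b). Thus the structure on $F$ has a solution. By (a) it is a model of $\psi$, a contradiction. $\square_{1.5}$

For the rest of the section, fix an ordinal $\alpha$ and a model $F$ of $\psi$ which presents an $\alpha$-consistent system.

**1.6 Definition.** 1) Let $N$ be the set of finite sequences of triples $(i,v,h)$, where $i\le n$, $v\in V$, and $h\subseteq E_v$ is finite. We call $u^\frown(i,v,h)$ a *child* of $u$ with *index* $i$ and *vertex* $v$.

2) For $j\in\{0,1\}$ define $t_j:N\to\{0,1\}$ by
$$t_j(\langle\rangle)=j,\qquad t_j(u^\frown(i,v,h))=1\iff h=\emptyset.$$
Let $P_j=\{u\in N:t_j(u)=1\}$.

3) $M_j$ is the $\tau$-structure with universe $F\cup N$ in which the predicate $F$ names $F$, the predicates of $\tau_1$ are as in $F$, and the others hold in exactly the following cases.

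- (a) ${\rm Ch}_i(u,v)$ is the set of children of $u$ with index $i$ and vertex $v$.
- (b) $u^\frown(i,v,h)\approx u^\frown(i,w,h')$ when $(v,h)\sim(w,h')$.
- (c) $d(u^\frown(i,v,h),\,u^\frown(i,v,h'))=(v,h+h')$.
- (d) $Z_\ell(u^\frown(0,v,h_0),\dots,u^\frown(n,v,h_n))$ when $\sum_{i\le n}|h_i|\equiv(\ell+t_j(u))\,c(v)$.

**1.7 Fact.** $(M_j,P_j)\models\Theta$ for $j=0,1$.

*Proof.* Clauses (a) and (c) of 1.4 are immediate. Clauses (b) and (d) hold because intersection distributes over $+$. In (e), the set in the second coordinate of the sum has parity
$$t_j(u)c(v)+(1+t_j(u))c(v)\equiv c(v).$$
In (f) we have $a^v_i=u^\frown(i,v,\emptyset)$. For fixed $i$ these nodes are pairwise related by $\approx$. For fixed $v$ they satisfy $Z_\ell$ with $\ell=t_j(u)$. $\square_{1.7}$

**1.8 Definition.** 1) A *shift* is a family $g=\langle g_{u,i}:u\in N,\ i\le n\rangle$ of finite subsets of $E$. Put $g_u=g_{u,0}+\dots+g_{u,n}$.

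2) Let $\pi_g$ be the identity on $F\cup\{\langle\rangle\}$, and let
$$\pi_g(u^\frown(i,v,h))=\pi_g(u)^\frown(i,\,v,\,h+(g_{u,i}\cap E_v)).$$
This maps the children of $u$ bijectively onto the children of $\pi_g(u)$, keeping index and vertex. So $\pi_g$ is a permutation of $F\cup N$.

3) A node $u$ is *flipped* by $g$ when $t_0(u)\ne t_1(\pi_g(u))$.

4) Let $U\subseteq N$ be finite, non-empty and closed under initial segments. Let $V(U,u)$ be the set of vertices of those children of $u$ which lie in $U$. For $\gamma\le\alpha$, the pair $(g,U)$ is *$\gamma$-good* when:

- (a) $g_{u,i}=\emptyset$ unless $u\in U$ and $u$ is flipped by $g$;
- (b) if $u\in U$ is flipped by $g$, then $(g_u,W)\in{\rm Pos}_\gamma$ for some $W\supseteq V(U,u)$.

**1.9 Fact.** If $(g,U)$ is $\gamma$-good, then $\pi_g\restriction(F\cup U)$ is a partial isomorphism from $M_0$ to $M_1$.

*Proof.* The whole map $\pi_g$ preserves, in both directions, every predicate other than $Z_0,Z_1$. This is clear for $F$, for $\tau_1$ and for the ${\rm Ch}_i$. For $D$, the same set is added to $h$ and to $h'$. For $\approx$, the same set $g_{u,i}\cap E_v\cap E_w$ is added to $h\cap E_w$ and to $h'\cap E_v$.

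A tuple has the form displayed in 1.6(3)(d) iff its image does. Take such a tuple from $U$, so that $u\in U$ and $v\in V(U,u)$. Applying $\pi_g$ changes $\sum_i|h_i|$ by $|g_u\cap E_v|$ modulo 2. By goodness, this is $c(v)$ if $u$ is flipped and $0$ otherwise. The right side of the congruence changes by $(t_0(u)+t_1(\pi_g(u)))\,c(v)$, which is the same amount. $\square_{1.9}$

**1.10 Claim.** *Assume $\beta<\gamma\le\alpha$, the pair $(g,U)$ is $\gamma$-good, and $\bar b$ is a tuple of at most $n$ members of $F\cup N$. Then there is a $\beta$-good pair $(g',U')$ such that $U\subseteq U'$, $\bar b\subseteq F\cup U'$, and $\pi_{g'}$ agrees with $\pi_g$ on $F\cup U'$.*

*Proof.* Let $U'$ consist of $U$ and all initial segments of the nodes in $\bar b$, these nodes included. For each $u\in U'$ flipped by $g$ we make three choices.

$(*)_1$ There is $W_u\supseteq V(U,u)$ with $(g_u,W_u)\in{\rm Pos}_\gamma$.

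[Why? For $u\in U$ this is goodness. For $u\notin U$, both $g_u$ and $V(U,u)$ are empty, and $(\emptyset,\emptyset)\in{\rm Pos}_\alpha\subseteq{\rm Pos}_\gamma$.]

$(*)_2$ There is $(Y_u,W'_u)\in{\rm Pos}_\beta$ extending $(g_u,W_u)$, with $V(U',u)\subseteq W'_u$.

[Why? By the definition of ${\rm Pos}_\gamma$.]

$(*)_3$ There is $i(u)\le n$ such that no child of $u$ in $U'\setminus U$ has index $i(u)$.

[Why? Each entry of $\bar b$ has at most one child of $u$ among its initial segments, and there are $n+1$ indices.]

For these $u$ put $g'_{u,i(u)}=g_{u,i(u)}+g_u+Y_u$, so that $g'_u=Y_u$. In all other cases let $g'_{u,i}=g_{u,i}$.

$(*)_4$ If $u^\frown(i,v,h)\in U'$, then $g'_{u,i}\cap E_v=g_{u,i}\cap E_v$.

[Why? We may assume that $u$ is flipped and $i=i(u)$. By $(*)_3$ this child is in $U$, so $v\in W_u$. By $(*)_2$, $(g_u+Y_u)\cap E_v=\emptyset$.]

By $(*)_4$ and induction on length, $\pi_{g'}$ agrees with $\pi_g$ on $U'$. In particular $g$ and $g'$ flip the same members of $U'$. So $(g',U')$ satisfies 1.8(4)(a) by construction, and it satisfies 1.8(4)(b) for $\beta$ by $(*)_2$. $\square_{1.10}$

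**1.11 Claim.** *Let $\varphi(\bar z)\in\mathbb L_{\infty,\omega}(\mathbf Q_n)(\tau)$ have rank $\le\gamma$, where $\gamma\le\alpha$. If $(g,U)$ is $\gamma$-good and $\bar a\subseteq F\cup U$, then*
$$M_0\models\varphi[\bar a]\iff M_1\models\varphi[\pi_g\bar a].$$

*Proof.* We use induction on $\varphi$, for all $\gamma,g,U,\bar a$ together. Atomic formulas are handled by 1.9. Negations and conjunctions are immediate.

Since $\exists$ is a quantifier of arity 1, it remains to treat
$$\varphi=Q\,\bar x_0,\dots,\bar x_k\,(\varphi_0(\bar x_0,\bar z),\dots,\varphi_k(\bar x_k,\bar z)),$$
where each $\bar x_m$ has length $\le n$. Let $\beta<\gamma$ be the largest of the ranks of the $\varphi_m$.

Let $m\le k$, and let $\bar b$ be any tuple from $F\cup N$ of the length of $\bar x_m$. Take $(g',U')$ from 1.10 and apply the induction hypothesis to it. As $\pi_{g'}$ and $\pi_g$ agree on $\bar a$ and on $\bar b$, we get
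$$M_0\models\varphi_m[\bar b,\bar a]\iff M_1\models\varphi_m[\pi_g\bar b,\pi_g\bar a].$$
So, for every $m$, the single bijection $\pi_g$ maps the relation defined by $\varphi_m(\bar x_m,\bar a)$ in $M_0$ onto the relation defined by $\varphi_m(\bar x_m,\pi_g\bar a)$ in $M_1$. Hence the two structures to which $Q$ is applied are isomorphic, or both empty. $\square_{1.11}$

*Proof of Theorem 1.3.* Take $\tau$ and $\Theta$ from 1.4. They do not depend on $\alpha$. Clause (a) holds as $n\ge2$, and (b) is 1.5.

For (c), let every $g_{u,i}$ be empty and let $U=\{\langle\rangle\}$. By $\alpha$-consistency, $(g,U)$ is $\alpha$-good. By 1.11, the node $\langle\rangle$ satisfies the same formulas of rank $\le\alpha$ in $M_0$ and in $M_1$. But $\langle\rangle\in P_1\setminus P_0$, and both $(M_j,P_j)$ are models of $\Theta$ by 1.7. $\square_{1.3}$

## §2 On logics with the Beth property

We now find a sentence $\psi$ as in 1.3 from any quantifier which is not first order.

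**2.1 Theorem.** *Let $K$ be a quantifier and $n\ge\max\{2,{\rm ar}(K)\}$.*

*1) If $K$ is not first order definable, then some sentence of $\mathbb L(Q_K)$ implicitly defines a unary predicate, over a vocabulary of arity $\le n+1$, and has no explicit definition in $\mathbb L(\mathbf Q_n)$.*

*2) We can get such a sentence with no explicit definition even in $\mathbb L_{\infty,\omega}(\mathbf Q_n)$, provided that at least one of the following holds:*

- *(a) $K$ is not definable in $\mathbb L_{\infty,\omega}$;*
- *(b) $K$ is non-empty and has no countable member.*

*Remark.* The arity $n+1$ is optimal. Suppose $\Theta$ implicitly defines a unary $P$ over a vocabulary of arity $\le n$. Consider the class of structures $(M,\{a\})$ such that $(M,P)\models\Theta$ for some $P\ni a$. It belongs to $\mathbf Q_n$, and it gives an explicit definition.

Two parity systems will suffice.

**2.2 Definition.** 1) For an infinite set $X$ disjoint from $\omega$, the system $\mathbf s_X$ has $V=\omega\cup X$ and $E=\omega\times X$, with:

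- (a) $E_k=\{0,\dots,k\}\times X$ and $c(k)=0$, for $k<\omega$;
- (b) $E_x=\omega\times\{x\}$ and $c(x)=1$, for $x\in X$.

2) For an ordinal $\alpha$, the system $\mathbf t_\alpha$ is defined as follows.

- (a) $V$ is the tree of finite sequences $s=\langle(\beta_0,m_0),\dots,(\beta_{l-1},m_{l-1})\rangle$ with $\alpha>\beta_0>\dots>\beta_{l-1}$ and all $m_i<\omega$. Put $\rho(s)=\beta_{l-1}$ if $l>0$, and $\rho(\langle\rangle)=\alpha$.
- (b) $E=V\setminus\{\langle\rangle\}$. The set $E_s$ consists of the immediate successors of $s$, together with $s$ itself if $s\ne\langle\rangle$.
- (c) $c(\langle\rangle)=1$, and $c(s)=0$ for all other $s$.

**2.3 Fact.** 1) $\mathbf s_X$ is $\alpha$-consistent for every $\alpha$.

2) In a structure presenting $\mathbf s_X$, for every $x\in X$ and $y\in S_x$ there is $k<\omega$ such that every $(k,h')\in H_k$ with $y\sim(k,h')$ satisfies $(k,x)\in h'$.

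3) $\mathbf t_\alpha$ is $\alpha$-consistent.

*Proof.* 1) Call a position $(Y,W)$ *initial* when $W\cap\omega=\{0,\dots,k-1\}$ for some $k<\omega$. Given such a position and any $x\in X\setminus W$, the point $e=(k,x)$ lies in $E_k\cap E_x$, and in no $E_w$ with $w\in W$. So for $v\in\{k,x\}$, one of
$$(Y,\,W\cup\{v\}),\qquad(Y+\{e\},\,W\cup\{v\})$$
is an initial position extending $(Y,W)$. Since $X$ is infinite, this step can be repeated until $W$ includes any prescribed finite subset of $V$. By induction on $\alpha$, all initial positions lie in ${\rm Pos}_\alpha$.

2) Let $y=(x,h)$. As $|h|$ is odd, there is $k$ with $(k,x)\in h$. Then $(k,x)\in h\cap E_k=h'\cap E_x$.

3) Let $Y_s$ be the set of non-empty initial segments of $s$, where $s$ counts as an initial segment of itself. Let $t\ne s$. Then $|Y_s\cap E_t|$ is $1$ if $t=\langle\rangle$, is $2$ if $t\in Y_s$, and is $0$ otherwise. So $(Y_s,W)$ is a position whenever $W$ is finite and $s\notin W$.

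We show by induction on $\rho(s)$ that every such position is in ${\rm Pos}_{\rho(s)}$. Given $\beta<\rho(s)$ and a finite $W_1$, choose $m$ such that $s'=s^\frown(\beta,m)\notin W\cup W_1$. By the induction hypothesis, $(Y_{s'},W\cup W_1)\in{\rm Pos}_\beta$. Now $Y_{s'}=Y_s\cup\{s'\}$, and $s'\in E_t$ only for $t\in\{s,s'\}$. Neither of these is in $W$, so this position extends $(Y_s,W)$.

Finally take $s=\langle\rangle$ and $W=\emptyset$. $\square_{2.3}$

**2.4 Convention.** Fix a quantifier $K$ with vocabulary $\sigma$. Each sentence $\psi$ below has a vocabulary $\tau_1$ consisting of $\sigma$, $\tau_0$, unary predicates $A,B$, a ternary predicate $G$, and possibly further predicates of arity $\le3$.

In a $\tau_1$-structure, $A$ and $B$ also denote the $\sigma$-structures induced on these predicates. For any element $p$ let $f_p=\{(a,b):G(p,a,b)\}$. Each $\psi$ is the conjunction of first order clauses and

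$\circledast$ $A$ and $B$ are disjoint and non-empty, $A\in K$, and $B\notin K$.

So $\psi\in\mathbb L(Q_K)$. Note that "$f_p$ is a partial isomorphism from $A$ to $B$" is first order, as $\sigma$ is finite.

**2.5 Claim.** *If $K$ is not closed under $\equiv_\infty$, then there is $\psi$ such that no model of $\psi$ has a solution, and some model of $\psi$ presents a system $\mathbf s_X$.*

*Proof.* Let $r=\max\{2,{\rm ar}(K)\}$. Let $\psi$ say $\circledast$ and:

- (a) if $y_i\sim y_j$ for all $i,j<r$, then $\bigcup_{i<r}f_{y_i}$ is a partial isomorphism from $A$ to $B$;
- (b) for every $x\in A\cup B$ there is $v\in V$ such that for every $y\in S_v$ there is $w\in V$ such that, for all $y'\in S_w$ with $y\sim y'$, the relation $f_{y'}$ covers $x$.

$(*)_1$ No model of $\psi$ has a solution.

[Why? Let $\langle y_v:v\in V\rangle$ be one, and let $f=\bigcup_v f_{y_v}$. By (a), any $r$ pairs from $f$ lie in a partial isomorphism. By the choice of $r$, $f$ itself is a partial isomorphism. Given $x\in A\cup B$, take $v$ as in (b), and then take $w$ for $y=y_v$. Since $y_v\sim y_w$, the relation $f_{y_w}$ covers $x$. So $f$ is an isomorphism from $A$ onto $B$, contradicting $\circledast$.]

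Now choose disjoint $A\in K$ and $B\notin K$ with $A\equiv_\infty B$, witnessed by $I$. The set $X=A\cup B$ is infinite, since otherwise $A\cong B$. Fix $f_*\in I$. For $f\in I$ and finite $X_0\subseteq X$, fix an extension ${\rm ext}(f,X_0)\in I$ of $f$ which covers every member of $X_0$.

Take a structure presenting $\mathbf s_X$, and interpret $A$, $B$ and $\sigma$ by the two chosen structures. For $y=(k,h)\in H_k$ with $k<\omega$, define
$$f^0=f_*,\qquad f^{j+1}={\rm ext}\bigl(f^j,\{x:(j,x)\in h\}\bigr)\ \text{ for }j\le k,\qquad f_y=f^{k+1}.$$
For all other elements $y$ let $f_y=\emptyset$. This interprets $G$.

$(*)_2$ This structure satisfies $\psi$.

[Why? Suppose $k\le k'<\omega$ and $(k,h)\sim(k',h')$. Then $h=h'\cap E_k$, so the two recursions agree for $j\le k$, and $f_{(k,h)}\subseteq f_{(k',h')}$. Hence the union in (a) is empty or belongs to $I$. For (b) take $v=x$, and take $w=k$ from 2.3(2). If $y'=(k,h')$ and $(k,x)\in h'$, then the last step in the definition of $f_{y'}$ covers $x$.] $\square_{2.5}$

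**2.6 Claim.** *If $K$ is closed under $\equiv_\infty$, then there is $\psi$ such that no model of $\psi$ has a solution and, for every $\alpha$ such that $K$ is not closed under $\equiv_\alpha$, some model of $\psi$ presents $\mathbf t_\alpha$.*

*Proof.* We use one more binary predicate $J$. Let $\psi$ say $\circledast$ and:

- (a) if $J(y,p)$, then $f_p$ is a partial isomorphism from $A$ to $B$;
- (b) there is $v\in V$ such that for every $y\in S_v$ there is $p$ with $J(y,p)$;
- (c) if $J(y,p)$ and $x\in A\cup B$, then there is $w\in V$ such that for every $y'\in S_w$ with $y\sim y'$ there is $p'$ such that $J(y',p')$ holds, $f_p\subseteq f_{p'}$, and $f_{p'}$ covers $x$.

$(*)_1$ No model of $\psi$ has a solution.

[Why? Given a solution, let $I=\{f_p:J(y_v,p)\text{ for some }v\in V\}$. By (a) and (b), this is a non-empty set of partial isomorphisms. Applying (c) with $y=y_v$ and $y'=y_w$ gives $I\to I$. So $A\equiv_\infty B$, contradicting $\circledast$ and the assumption on $K$.]

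Now let $A\in K$ and $B\notin K$, and let $\langle I_\beta:\beta\le\alpha\rangle$ witness $A\equiv_\alpha B$. To a structure presenting $\mathbf t_\alpha$, add $A$, $B$, and the members of $\bigcup_\beta I_\beta$ as new elements. Let $f_p=p$ for $p\in\bigcup_\beta I_\beta$, and $f_p=\emptyset$ otherwise. Let $J(y,p)$ hold iff $y=(s,h)\in H_s$ for some $s$, the set $h$ contains an immediate successor of $s$, and $p\in I_{\rho(s)}$.

$(*)_2$ This structure satisfies $\psi$.

[Why? Clause (a) is clear. For (b) take $v=\langle\rangle$, since a subset of $E_{\langle\rangle}$ of odd size contains an immediate successor of $\langle\rangle$.

For (c), suppose $J((s,h),p)$, and let $w\in h$ be an immediate successor of $s$. Let $(w,h')\in S_w$ with $(s,h)\sim(w,h')$. Then $w\in h\cap E_w\subseteq h'$. As $|h'|$ is even, $h'$ has another member, which must be an immediate successor of $w$. As $\rho(w)<\rho(s)$, some $p'\in I_{\rho(w)}$ extends $p$ and covers $x$. Then $J((w,h'),p')$ holds.] $\square_{2.6}$

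The next claim is needed only for 2.1(2)(b).

**2.7 Claim.** *Assume $K$ is closed under $\equiv_\infty$, is non-empty, and has no countable member. Then the conclusion of 2.5 holds.*

*Proof.* We use a unary predicate $O$, binary predicates $<$ and $J$, and a ternary predicate ${\rm Ls}$. Write $I_k=\{f_p:J(k,p)\}$. Let $\psi$ say $\circledast$ and:

- (a) $O\subseteq V$, the relation $<$ linearly orders $O$, and every member of $O$ which is not least has an immediate predecessor;
- (b) for $k\in O$, $I_k$ is a non-empty set of partial isomorphisms from $A$ to $B$, and $I_k\to I_j$ whenever $j<k$ in $O$;
- (c) for all $y$ and $j$ there is at most one $a$ with ${\rm Ls}(y,j,a)$;
- (d) for every $a\in A$ there is $v\in V$ such that for every $y\in S_v$ there is $k\in O$ such that every $y'\in S_k$ with $y\sim y'$ satisfies ${\rm Ls}(y',j,a)$ for some $j\in O$.

$(*)_1$ In every model of $\psi$, the set $O$ is countable.

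[Why? If $k_0>k_1>\dots$ in $O$, then $\bigcup_m I_{k_m}$ witnesses $A\equiv_\infty B$, which is impossible. So $O$ is well ordered. By (a) its order type is at most $\omega$.]

$(*)_2$ No model of $\psi$ has a solution.

[Why? Given a solution, (d) shows that every $a\in A$ satisfies ${\rm Ls}(y_k,j,a)$ for some $k,j\in O$. By (c) and $(*)_1$, $A$ is countable. But $A\in K$.]

For the required model, take $A\in K$ and a countable $B$ elementarily equivalent to $A$ and disjoint from it. Then $B\notin K$. Start with a structure presenting $\mathbf s_X$ for $X=A$. Add $B$, and let $(O,<)=(\omega,<)$.

Add the finite partial isomorphisms from $A$ to $B$ as elements, with $f_p=p$. Let $J(k,p)$ mean that $p$ preserves all first order formulas of rank $\le k$. Then (b) holds by Fraïssé's theorem. For $y'=(k,h')\in H_k$, let ${\rm Ls}(y',-,-)$ enumerate the finite set $\{a:(k,a)\in h'\}$ by an initial segment of $\omega$, and let ${\rm Ls}$ hold in no other case. Then (c) is clear, and (d) follows from 2.3(2). $\square_{2.7}$

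*Proof of Theorem 2.1.* In each case we apply 1.3 with $\mathcal L=\mathbb L(Q_K)$. The bound on the arity follows from 1.3(a) and 2.4.

First suppose that $K$ is not closed under $\equiv_\infty$. Take $\psi$ from 2.5. By 2.3(1), the resulting $\Theta$ has no explicit definition of any rank in $\mathbb L_{\infty,\omega}(\mathbf Q_n)$. This gives both parts.

Now suppose that $K$ is closed under $\equiv_\infty$.

For (1), take $\psi$ from 2.6. By 0.7, $K$ is not closed under $\equiv_k$ for any $k<\omega$. By 2.3(3), the single sentence $\Theta$ has no explicit definition of finite rank, so it has none in $\mathbb L(\mathbf Q_n)$.

For (2)(a), take the same $\psi$. By 0.7, the argument now applies to every ordinal rank.

For (2)(b), take $\psi$ from 2.7 and use 2.3(1). $\square_{2.1}$

**2.8 Conclusion.** *1) If $\mathcal L$ is a logic and ${\rm Beth}(\mathcal L,\mathbb L(\mathbf Q_n))$ holds for some $n$, then $\mathcal L$ is equivalent to $\mathbb L$.*

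*2) Let $\mathbf Q$ be a family of quantifiers of bounded arity, for example a finite one. The following are equivalent:*

- *(a) $\mathbb L(\mathbf Q)$ has interpolation;*
- *(b) $\mathbb L(\mathbf Q)$ has the Beth property;*
- *(c) every member of $\mathbf Q$ is first order definable.*

*Proof.* 1) Let $K$ be the class of models of a sentence of $\mathcal L$. Increasing $n$ preserves the hypothesis, so assume $n\ge\max\{2,{\rm ar}(K)\}$. If $K$ is not first order, take $\Theta$ from 2.1(1). It is the conjunction of $\circledast$ and a first order sentence, so it is expressible in $\mathcal L$. This contradicts the hypothesis.

2) Interpolation implies the Beth property, and (b) implies (c) by part (1). If (c) holds, then $\mathbb L(\mathbf Q)$ is equivalent to $\mathbb L$, and Craig's theorem gives (a). $\square_{2.8}$

**2.9 Conclusion.** *If $\mathcal L$ is a logic and ${\rm Beth}(\mathcal L,\mathbb L_{\infty,\omega}(\mathbf Q_n))$ holds for some $n$, then $\mathcal L\le\mathbb L_{\infty,\omega}$, and every satisfiable sentence of $\mathcal L$ has a countable model.*

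*Proof.* Argue as in 2.8(1), using 2.1(2). $\square_{2.9}$

**2.10 Conclusion.** *Let $C$ be a class of regular cardinals with $\emptyset\ne C\ne{\rm Reg}$. No logic between $\mathbb L(Q^{\rm cf}_C)$ and $\mathbb L_{\infty,\omega}(\mathbf Q_n)$ has the Beth property. In particular, the Beth closure of $\mathbb L(Q^{\rm cf}_C)$ is not generated by quantifiers of bounded arity.*

*Proof.* Take $\kappa\in C$ and $\lambda\in{\rm Reg}\setminus C$. The lexicographic orders $\kappa\times\mathbb Q$ and $\lambda\times\mathbb Q$ are dense without endpoints, so they are $\equiv_\infty$-equivalent. They have cofinalities $\kappa$ and $\lambda$, so $Q^{\rm cf}_C$ distinguishes them. Hence $\mathbb L(Q^{\rm cf}_C)\not\le\mathbb L_{\infty,\omega}$, and 2.9 applies. $\square_{2.10}$

**2.11 Remark.** 1) The bound on the arity in 2.8 is necessary, even for compact logics, by the example in [Sh:199]. Applying one quantifier to tuples of every length gives a family of unbounded arity, so 2.8 does not in general cover that convention.

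2) In 2.9 we cannot conclude that $\mathcal L$ is first order, since $\mathbb L_{\omega_1,\omega}$ has interpolation by Lopez-Escobar [LE65].

3) Closure under relativization is necessary. Add to $\mathbb L$ only the unrelativized statement "the universe is uncountable". Every formula is then equivalent to one first order formula on countable structures, and to another on uncountable structures. By the Löwenheim–Skolem theorems, an implicit definition splits into two first order implicit definitions, one over all structures and one over all infinite structures. Beth's theorem applies to each, so this proper extension has the Beth property.
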